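\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\title{Square classes and the $u$-invariant of a rational function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hh}{\mathbb H}
\newcommand{\pp}{\mathbb P}
\newcommand{\zz}{\mathbb Z}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mg}[1]{{#1}^{\times}}
\newcommand{\sq}[1]{{#1}^{\times 2}}
\newcommand{\scg}[1]{\mg{#1}/\sq{#1}}
\newcommand{\vf}{\varphi}
\newcommand{\ee}{\mathbf e}
\newcommand{\cd}{\mathsf{cd}}
\newcommand{\N}{\mathsf N}
\newcommand{\Or}{\mathsf O}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Spec}{\mathsf{Spec}\,}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\newtheorem*{thmC}{Theorem~C}
\newtheorem*{qu*}{Questions}
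\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{exs}[equation]{Examples}
\renewenvironment{proof}{\par\noindent{\em Proof:}}{\hfill$\Box$\medskip}

\begin{document}

\begin{abstract}
Let $E$ be a nonreal field of characteristic different from $2$ whose absolute Galois group has a finitely generated Sylow $2$-subgroup.
It is shown that the $u$-invariant of $E(X)$ is finite and equal to $2^{c+1}$, where $c$ is the cohomological $2$-dimension of $E$.
The formula can fail without finite generation.
The proof deforms orthogonal bundles along a nodal hyperelliptic curve and converts the resulting relations between square classes into a valuation.
It also shows, for an arbitrary base field, that anisotropic $5$-dimensional forms over $E(X)$ exist only if some curve of genus at most one over a finite extension of $E$ has no point of odd degree.

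\medskip\noindent
{\sc Classification (MSC 2020):} 11E04, 11E81, 12E30, 12J10, 14D20
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a nonreal field of characteristic different from $2$.
Its \emph{$u$-invariant} $u(E)$ is the supremum of the dimensions of the anisotropic quadratic forms over~$E$.
A long-standing problem is to control $u(E(X))$ in terms of $E$, or just to decide when it is finite.

Write $\cd_2(E)$ for the cohomological $2$-dimension of $E$.
One always has $u(E(X))\geq 2^{\cd_2(E)+1}$.
Equality holds for function fields over finite or algebraically closed fields, by Tsen-Lang theory, for $p$-adic fields \cite{PS, HHK, Leep13}, and for pseudo-algebraically closed fields \cite{Efr, BG}.
These proofs depend on a concrete description of $E$, or on the existence of many rational points over $E$.

Becher and Gupta \cite{BG} raise the problem for fields of which only the absolute Galois group is known.
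They ask whether quasi-finite fields are weakly square-reflexive, a property which would give $u(E(X))\leq 4$.
They also recall that the cohomological dimension alone does not determine $u(E(X))$: Colliot-Th\'el\`ene and Madore \cite{CTM} constructed a field $E$ with a free pro-$2$ absolute Galois group and $u(E(X))>4$.

Our main result (Corollary~\ref{C:main}) is that such behaviour requires an infinitely generated Sylow $2$-subgroup, whatever the cohomological dimension.
Finite generation of profinite groups is meant topologically.

\begin{thmA}
Assume that the Sylow $2$-subgroups of the absolute Galois group of $E$ are finitely generated.
Then $\cd_2(E)$ is finite and
$$u(E(X))\,=\,2^{\cd_2(E)+1}\,.$$
\end{thmA}

No valuation on $E$ is assumed, and $E$ need not be large.
For quasi-finite fields we obtain $u(E(X))=4$.
If $E$ has finitely many square classes and no proper extension of odd degree, we obtain that $u(E)$ is a power of $2$ and that $u(E(X))=2u(E)$.

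The proof goes through a local-global principle.
Over $E(X)$, the valuations that are trivial on $E$ do not detect anisotropy in general, as is seen in \cite{BG} for $E=\mathbb C(\!(t)\!)$.
We therefore bring in the completions of $E$ itself (Theorem~\ref{T:binary}).

\begin{thmB}
Assume that $E$ has finitely many square classes, no proper extension of odd degree, and finite transcendence degree over its prime field.
A form over $E(X)$ of dimension at least $6$ which is divisible by a binary form is isotropic if and only if it is isotropic over the following fields:
\begin{enumerate}[$(i)$]
\item the completions of $E(X)$ at the closed points of $\pp^1_E$;
\item the fields $E_v(X)$, where $E_v$ is the completion of $E$ at a valuation of rank one.
\end{enumerate}
\end{thmB}

Here is the idea.
By Tsen's theorem, it is enough to descend isotropy from $E(\sqrt t)(X)$ to $E(X)$.
For suitable polynomials $P$, the curve $Y^2=tP(T)^2$ consists of two conjugate lines, and the form is isotropic over $L(X)$ for each residue field $L$ of this curve.
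In Section~\ref{S:deform} we show that this persists for the nearby curves $Y^2=tf(T)$.
Hence $t$ may be multiplied by the values of $f$.
Either we reach a square in finitely many steps, or all these values lie in a proper subgroup of $\mg E$.
In Section~\ref{S:val} we show that the second case gives a valuation at which the form stays anisotropic.
Complete base fields are treated in Section~\ref{S:complete}.
In Section~\ref{S:main} we conclude by induction, using Theorem~B to remove a spinor norm obstruction for general forms.

Smoothing rational curves over large fields goes back to Koll\'ar \cite{Kol}, and killing obstructions by elementary transformations to de~Jong \cite{dJ}.
Our handling of lattices follows the theory of spinor genera of Eichler and Kneser.
The ring in Section~\ref{S:val} is modelled on the description of the overgroups of a nonsplit torus in $\mathsf{GL}_2$ (see \cite{Koi}), and it takes over the role of rigid elements \cite{AEJ}.
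For complete fields we rely on theorems of Mehmeti \cite{Meh}, of Jahnke and Kartas \cite{JK}, and of Kuhlmann \cite{Kuh}.

The deformation step needs no finiteness assumption.
It is asked in \cite[Section~7]{BG} whether $E$ is square-reflexive when all hyperelliptic curves over $E$ have points of odd degree.
If finite extensions of $E$ are included, then for the $u$-invariant the curves of genus at most one suffice (Theorem~\ref{T:quartic}).

\begin{thmC}
Assume that, for every finite extension $L/E$ and every separable $f\in L[T]$ of degree $2$ or $4$, the affine curve $Y^2=f(T)$ has a point of odd degree over~$L$.
Then $u(E(X))\leq 4$.
\end{thmC}

The finiteness problem for arbitrary base fields is not settled here.
Nor do we decide weak square-reflexivity, or treat the quadratically closed fields considered in \cite{BG}.
A finitely generated profinite group can have infinitely generated Sylow subgroups, so the following are the nearest cases not covered.

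\begin{qu*}
Does the formula in Theorem~A
\begin{enumerate}[$(1)$]
\item hold whenever the absolute Galois group of $E$ is finitely generated?
\item extend to $u(E(X_1,\dots,X_n))=2^{\cd_2(E)+n}$?
\end{enumerate}
\end{qu*}

\section{Preliminaries}\label{S:prelim}

Fields have characteristic different from $2$, with the exception of certain residue fields.
A \emph{form} is a regular quadratic form, and $\hh$ is the hyperbolic plane.
We use Springer's theorems on extensions of odd degree and on henselian valued fields, and Milnor's exact sequence for the Witt ring of a rational function field; see \cite{Lam}.

A field $k$ is \emph{$2$-special} if it has no proper finite extension of odd degree.
Then $k$ is perfect and infinite, and its finite extensions are towers of quadratic extensions.
Every field $E$ has an \emph{odd closure}, that is, a $2$-special extension which is a union of finite extensions of odd degree.
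Its absolute Galois group is a Sylow $2$-subgroup of that of $E$.
This group is finitely generated if and only if the odd closure has finitely many square classes.

Let $\nu(k)$ be the supremum of the integers $n$ such that $k$ has an anisotropic $n$-fold Pfister form.
If $k$ is nonreal, then $2^{\nu(k)}\leq u(k)\leq|\scg k|$, by Kneser's bound \cite[Chap.~XI, Section~6]{Lam}.
If $k$ is an odd closure of $E$, then $\nu(k)=\cd_2(k)=\cd_2(E)$, by the Milnor conjectures \cite{Voe, OVV}.

We call $k$ \emph{admissible} if it is nonreal and $2$-special, has finitely many square classes, and has finite transcendence degree over its prime field.
Finite extensions of admissible fields are admissible.

A \emph{place} of $k$ is a valuation $v$ of rank one, up to equivalence.
We write $\mc O_v$, $\mf m_v$, $\kappa_v$ and $k_v$ for its ring, maximal ideal, residue field and completion.
Valuations on an admissible field have finite rank.
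Hence, for each valuation ring $\mc O\neq k$, there is a place $v$ with $\mf m_v\subseteq\mc O\subseteq\mc O_v$.
If $k$ is perfect, then its henselisation at a place $v$ is existentially closed in $k_v$; see \cite{MB}.

A subset $U\subseteq k^m$ is a \emph{neighbourhood} of $a\in k^m$ if there is a smooth morphism $Y\to\mathbb A^m_k$ such that the image of $Y(k)$ contains $a$ and is contained in $U$.
Neighbourhoods are stable under finite intersections and under preimages by polynomial maps.

\begin{prop}[Colliot-Th\'el\`ene]\label{P:large}
If $k$ is $2$-special, then every neighbourhood of a point of $k$ is infinite.
\end{prop}
\begin{proof}
A $2$-special field is large, which means that a smooth connected variety over it with a rational point has a Zariski dense set of rational points; see \cite{CT, Pop}.
\end{proof}

For a quadratic space $W$, let $\Or'(W)$ be the kernel of the spinor norm on $\SO(W)$.
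We identify $\Lambda^2W$ with the Lie algebra of $\SO(W)$.
For an isotropic vector $e$ and $a\in e^\perp$, the \emph{Eichler transformation} $\exp(e\wedge a)$ is an isometry, given by a polynomial of degree at most $2$ in $a$.
We need the following classical facts.

\begin{prop}\label{P:classical}
Let $W$ be a quadratic space over a field.
\begin{enumerate}[$(a)$]
\item $\SO(W)$ satisfies weak approximation.
\item If $\dim W\geq 3$ and $e,e'$ is a hyperbolic pair in $W$, then $\Or'(W)$ is generated by the elements $\exp(e\wedge a)$ and $\exp(e'\wedge a)$ with $a\in\{e,e'\}^\perp$.
\item Over a complete nondyadic discretely valued field, $\Or(W)$ is transitive on the self-dual lattices in $W$. The stabiliser of such a lattice is generated by reflections in lattice vectors whose value is a unit.
\end{enumerate}
\end{prop}
\begin{proof}
For $(a)$, write a rotation as a product of reflections and approximate the vectors. For $(b)$ and $(c)$, see \cite{HO} and \cite[Section~92]{OM}.
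\end{proof}

\section{Deforming a nodal hyperelliptic curve}\label{S:deform}

In this section $k$ is an infinite perfect field, and $F$ is either $k$ or $k(X)$.
For an extension $L/k$ we write $LF$ for $L$ or $L(X)$, respectively.

Let $\vf$ be a form over $F$.
We denote by $\mc P(\vf)$ the set of nonconstant monic separable $P\in k[T]$ such that $\vf$ is isotropic over $k(\rho)F$ for every root $\rho$ of $P$.
We call $\vf$ \emph{deformable} if the following holds:
\begin{quotation}
Let $t\in\mg k\smallsetminus\sq k$ be such that $\vf$ is isotropic over $F(\sqrt t)$, and let $P\in\mc P(\vf)$ have degree $d$.
Then $P^2$ has a neighbourhood $U$ in the space of monic polynomials of degree $2d$ such that $\vf$ is isotropic over $F(\sqrt{tf(a)})$ for all $f\in U$ and all $a\in k$.
\end{quotation}
It is essential that $U$ does not depend on $a$.

Given $t$ and $P$ as above, we set
$$K=k(\sqrt t),\qquad A=k[T]/(P),\qquad A_K=K[T]/(P).$$
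Let $B$ be the affine space of monic polynomials of degree $2d$.
For $f\in B$, let $H_f\to\pp^1$ be the double cover $Y^2=tf(T)$, with algebra $\mc O\oplus\mc O(-d)$.
These curves form a flat projective family over $B$.
We write $H$ for the curve with $f=P^2$.
Its affine ring is $k[T]+PK[T]$.
Thus its normalisation $\pi:\pp^1_K\to H$ is the pinching of $\pp^1_K$ along $\Spec A_K\to\Spec A$.
Morphisms and vector bundles on $H$ can therefore be glued from $\pp^1_K$ and $\Spec A$ along $\Spec A_K$, also after flat base change; see \cite{Fer}.

\begin{lem}\label{L:vanish}
Let $\mc T$ be a coherent sheaf on $H$.
If there is a generically surjective map $\mc O(e)^N\to\pi^*\mc T$ with $e\geq d$, then $H^1(H,\mc T)=0$.
\end{lem}
\begin{proof}
The conductor ideal $\mc I\subseteq\mc O_H$ is $\pi_*\mc O(-d)$, so $\mc I\otimes\mc T=\pi_*(\pi^*\mc T(-d))$.
We get a generically surjective map $\pi_*\mc O(e-d)^N\to\mc T$.
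On a curve, such a map is surjective on $H^1$.
\end{proof}

\begin{prop}\label{P:def0}
Every form of dimension at least $3$ over $k$ is deformable.
\end{prop}
\begin{proof}
Let $Q$ be the projective quadric, $m$ its dimension, and $o\in Q(K)$.
The complement in $Q_K$ of the tangent hyperplane at $o$ is a quadratic space $(\mathbb A^m_K,q)$.
Its translations extend to automorphisms of $Q_K$ fixing $o$, and $w/q(w)$ gives local coordinates at $o$.
Rational points are dense on isotropic quadrics, so there is a point $z\in Q(A)$ which lies in $\mathbb A^m(A_K)$ after base change.
Represent it by $w\in K[T]^m$ of degree less than $d$, and choose $w_0\in K^m$ with $q(w_0)\neq0$.

The polynomial $w+Pw_0$ defines a morphism $\pp^1_K\to Q$, which glues with $z$ to a morphism $\gamma:H\to Q$.
The local coordinates at $o$ pull back to functions vanishing to order at least $d$ at infinity.
Hence the translation vector fields give a generically surjective map $\mc O(d)^m\to\pi^*\gamma^*T_Q$.
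By Lemma~\ref{L:vanish}, $H^1(H,\gamma^*T_Q)=0$.
So the scheme of morphisms $H_f\to Q$ is smooth over $B$ at $\gamma$.
For $f$ in a neighbourhood of $P^2$ we get a $k$-morphism $H_f\to Q$, which we evaluate at a point above $T=a$.
\end{proof}

For forms over $k(X)$, a stack of orthogonal bundles replaces the quadric.
A subscript $c$ denotes completion at a closed point $c$ of the projective line with coordinate $X$.

\begin{thm}\label{T:def1}
Let $\vf$ be a form of dimension at least $5$ over $k(X)$. Assume:
\begin{enumerate}[$(i)$]
\item $\vf$ is isotropic over $k(X)_c$ for every closed point $c$.
\item If $L/k$ is finite and $\vf_{L(X)}\simeq\hh\perp\psi$, then $\psi\perp -g\psi$ is isotropic for every $g\in\mg{L(X)}$.
\end{enumerate}
Then $\vf$ is deformable.
\end{thm}

\begin{proof}
Let $V$ be the quadratic space of $\vf$, and write $\dim V=n+2$.

\smallskip\noindent
\emph{Step 1: Framed bundles.}
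Choose a finite set $S$ of closed points of $\pp^1_k$ which contains $\infty$ and outside which $\vf$ is unramified.
Let $\mc C\to\pp^1_k$ be the stack of square roots along $S$, and $\mc S\subseteq\mc C$ the reduced preimage of $S$.
For a finite extension $L/k$, we also write $S$ for the preimage of $S$ in $\pp^1_L$.

An orthogonal bundle on $\mc C_L$ is given by a quadratic space $W$ over $L(X)$ and a self-dual lattice at each closed point $c$, almost all spanned by one basis of $W$.
For $c\notin S$ the lattice lies in $W_c$.
For $c\in S$ it is a Galois stable lattice in $W_c\otimes L(X)_c(\sqrt{\varpi_c})$, where $\varpi_c$ is a uniformiser.
The restriction to $\mc S_L$ records the two residue forms at the points of $S$.

By $(i)$, we can extend $V$ to an orthogonal bundle $\mc V$ on $\mc C$ whose lattice at each $c\in S$ contains a hyperbolic pair $\ee_c$ of $V_c$.
Then $\mc V|_{\mc S}=\hh\perp\mc N$, where $\mc N$ has rank $n$.
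A \emph{framed bundle} over a $k$-scheme $Z$ is an orthogonal bundle on $\mc C\times Z$ with an isometry from its restriction to $\mc S\times Z$ onto the pullback of $\mc N$.

If there is a framed bundle over a finite extension $L/k$, then $\vf_{L(X)}$ is isotropic.
Indeed, let $W$ be its generic fibre.
The form $V_{L(X)}\perp-W$ is unramified outside $S$ and hyperbolic at the points of $S$.
By Milnor's exact sequence its Witt class comes from $L$, and it is zero because $\infty\in S$.
As $\dim W=n$, the claim follows.

It is thus enough to find a framed bundle over $H_f$ for all $f$ in a neighbourhood of $P^2$.

\smallskip\noindent
\emph{Step 2: Normalised bundles.}
Let $L/k$ be finite with $\vf_{L(X)}$ isotropic.
In this step and the next, we extend $V$ and $\mc V$ to $L$.
For $c\in S$, let $G_c\subseteq\SO(V_c)$ consist of the isometries that preserve the lattice of $\mc V$ and induce the identity on its reduction.
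It is an open subgroup.
Each of its elements has a square root in $G_c$, given by the binomial series, so $G_c\subseteq\Or'(V_c)$.

By Witt's theorem and weak approximation, $V$ has a hyperbolic pair $\ee$ with $\ee\in G_c\ee_c$ for all $c\in S$.
Set $W=\ee^\perp$.
At $c\in S$ we take the orthogonal complement of $\ee$ in the lattice of $\mc V$. Its reduction is $\mc N$, which gives the framing.

At $c\notin S$ the space $W_c$ is unramified.
It is isotropic, by $(ii)$ applied to a uniformiser $g$ at $c$.
Hence $\Or(W_c)$ realises all pairs consisting of a determinant and a spinor norm.
By Proposition~\ref{P:classical}$(c)$, we can choose a self-dual lattice $\Lambda_c\subseteq W_c$ with
$$\mc O_c\,\ee\perp\Lambda_c\ \in\ \Or'(V_c)\,\mc V_c\,.$$
For almost all $c$ we arrange that $\mc O_c\,\ee\perp\Lambda_c=\mc V_c$.
A framed bundle obtained in this way is called \emph{normalised}.
It remains normalised over finite extensions of $L$.

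\smallskip\noindent
\emph{Step 3: Comparing normalised bundles.}
Consider two normalised bundles over $L$, given by $(\ee,W,\Lambda_c)$ and $(\ee',W',\Lambda'_c)$.
We claim that there is an isometry $h:W\to W'$ which respects the lattices and framings along $S$ and satisfies
\begin{equation}\label{E:orbit}
h^{-1}\Lambda'_c\ \in\ \Or'(W_c)\,\Lambda_c\qquad\text{for all }c\notin S.
\end{equation}

Choose $h\in\SO(V)$ with $h\ee=\ee'$.
For each $c\in S$, some element of $G_c$ also takes $\ee$ to $\ee'$.
By weak approximation in $\SO(W)$, we may thus assume that $h\in G_c$ for all $c\in S$.
The spinor norm $g$ of $h$ is then a square at these points.
Let $\psi$ be the form on $W$.
By $(ii)$, the quadric $\psi(a)=g\psi(b)$ is isotropic, so its smooth locus satisfies weak approximation.
At $c\in S$ it has points $(\sqrt g\,b,b)$ with $\psi(b)\neq 0$.
For a rational point $(a,b)$ close to these, the product of the reflections in $a$ and $b$ lies in all $G_c$ and has spinor norm $g$.
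Multiplying $h$ by it on the right, we achieve that $h\in\Or'(V)$.

For $c\notin S$, write $h^{-1}\Lambda'_c=\sigma\Lambda_c$ with $\sigma\in\Or(W_c)$.
The lattices $\mc O_c\,\ee\perp\Lambda_c$ and $\mc O_c\,\ee\perp\sigma\Lambda_c$ lie in one orbit of $\Or'(V_c)$.
So the spinor norm of $\sigma$ is the class of a unit.
Since $\Lambda_c$ has a hyperbolic summand, its stabiliser realises every unit spinor norm with either determinant.
We can therefore take $\sigma\in\Or'(W_c)$, which proves \eqref{E:orbit}.

\smallskip\noindent
\emph{Step 4: Interpolation.}
Choose a normalised bundle $\mc E$ over $K$, given by $(W,\Lambda_c)$, and a framed bundle $\mc E_A$ over $A$ which is normalised on each factor.
Apply Step~3 over each factor of $A_K$.
It shows that $\mc E_A\otimes K$ is obtained from $\mc E\otimes_KA_K$ by changing the lattices above finitely many closed points $c\notin S$ of $\pp^1_K$.
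By Proposition~\ref{P:classical}$(b)$, the change at $c$ is a product of Eichler transformations for one hyperbolic pair of $W_c$, with parameters in $W_c\otimes_KA_K$.

Lift these parameters to polynomials in $T$ whose coefficients are orthogonal to the pair.
We get a family of self-dual lattices at $c$, parametrised by $\mathbb A^1_K$ and lying between $\varpi_c^r\Lambda_c$ and $\varpi_c^{-r}\Lambda_c$ for some $r$.
Such lattices are parametrised by a projective $K$-scheme, so the family extends to $\pp^1_K$.
This yields a framed bundle $\mc E'$ over $\pp^1_K$ whose restriction to $A_K$ is isomorphic to $\mc E_A\otimes K$.

\smallskip\noindent
\emph{Step 5: Positivity.}
For a framed bundle over $Z$, let $\mf g$ be its adjoint bundle and $p:\mc C\times Z\to Z$ the projection, and set
$$\mc T_Z=R^1p_*\,\mf g(-\mc S).$$
This sheaf commutes with base change, because $\mc C$ is a tame stack of dimension one.

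Fix a root $\rho$ of $P$ in an algebraic closure of $K$, and let $\mf g_\rho$ be the adjoint bundle of $\mc E'$ at $T=\rho$.
Let $c$ be a $K$-rational point outside $S$ that was not used in Step~4.
For an isotropic vector $e\in\Lambda_c$ and $a\in\Lambda_c\cap e^\perp$, the principal part $\varpi_c^{-1}e\wedge a$ defines a class in $H^1(\mf g_\rho(-\mc S))$.

These classes span.
Indeed, by Serre duality, a nonzero linear form on this space is given by a nonzero section of $\mf g_\rho^\vee\otimes\omega_{\mc C}(\mc S)$.
This section is nonzero at all but finitely many $c$.
The space $\Lambda_c/\varpi_c\Lambda_c$ is isotropic of dimension $n\geq3$, so the reductions of the elements $e\wedge a$ span its exterior square.

Successively, we thus find $(c_i,e_i,a_i)$ for $1\leq i\leq N$, with distinct points $c_i$, whose classes span.
Replace the lattice at $c_i$ by
$$\exp(s_i\varpi_{c_i}^{-1}e_i\wedge a_i)\,\Lambda_{c_i},$$
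and extend to $s_i=\infty$ as in Step~4.
This gives a framed bundle over $Z=\pp^1_K\times(\pp^1_K)^N$.
At $(\rho,0,\dots,0)$, the Kodaira-Spencer map to $\mc T_Z$ takes the vectors $\partial/\partial s_i$ to the chosen classes, up to sign.

Now restrict to the curve $s_1=\dots=s_N=P(T)$.
The bundle over $A_K$ is unchanged, and the tangent bundles of the last $N$ factors restrict to $\mc O(2d)$.
So we have a framed bundle over $\pp^1_K$ which glues with $\mc E_A$ to a framed bundle over $H$, together with a map
$$\mc O(2d)^N\to\mc T_{\pp^1_K}=\pi^*\mc T_H\,.$$
This map is surjective at $\rho$, hence generically surjective.
Lemma~\ref{L:vanish} gives
$$H^2(\mc C\times H,\mf g(-\mc S))=H^1(H,\mc T_H)=0\,.$$

\noindent
\emph{Step 6: Deformation.}
Framed bundles over the curves $H_f$ form an algebraic stack which is locally of finite presentation over $B$; see \cite{HR}.
The obstructions to deforming our bundle lie in the group just shown to vanish.
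So the stack is smooth over $B$ at a $k$-point above $P^2$.
This point lifts to a $k$-point of a smooth chart, by \cite[Th\'eor\`eme~6.3]{LMB}.
Hence there is a framed bundle over $H_f$ for all $f$ in a neighbourhood of $P^2$.
\end{proof}

\section{Valuations from square classes}\label{S:val}

In this section $k$ is admissible.

\begin{prop}\label{P:character}
Let $K=k(\theta)$ with $\theta^2=t\in\mg k\smallsetminus\sq k$.
Let $\chi:\mg K\to\{\pm1\}$ be a nontrivial character which is trivial on $\mg k$.
Assume that there exists $\beta\in\mg k$ with
$$\chi(a+\beta+\theta)=\chi(a+\theta)\qquad\text{for all }a\in k.$$
Then there is a finite set $\Sigma$ of places of $k$ such that $\chi=\prod_{v\in\Sigma}\chi_v$, where $K_v=K\otimes_kk_v$ is a field and $\chi_v$ is a continuous character of $\mg{K}_v/\mg{k}_v$.
\end{prop}

\begin{proof}
Let $\Gamma$ be the group of $k$-linear automorphisms $g$ of $K$ with $\chi\circ g=\pm\chi$.
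It contains the multiplications by elements of $\mg K$.
For $b\in k$, let $u_b$ be the automorphism fixing $1$ and taking $\theta$ to $\theta+b$.
We set
$$\mf a=\{b\in k\mid u_b\in\Gamma\}\qquad\text{and}\qquad R=\{r\in k\mid r\mf a\subseteq\mf a\}.$$
Then $\mf a$ is an additive group containing $\beta$, and $R$ is a ring.
If $\mf a=k$, then $\chi$ is constant on $K\smallsetminus k$, and $\theta(1+\theta)=t+\theta$ shows that $\chi$ is trivial.
So $\mf a\neq k$, and consequently $R\neq k$.

If $g\in\Gamma$ fixes $1$, then $g^{-1}u_bg=u_{b\det g}$, so $\det g$ is a unit of $R$.
For $z=a+\theta$ with $a\in k$, we apply this to $g:x\mapsto u_{\pm\beta}(z)^{-1}u_{\pm\beta}(zx)$.
It gives
$$\frac{\N_{K/k}(z\pm\beta)}{\N_{K/k}(z)}=1+\frac{\beta^2\pm2a\beta}{a^2-t}\ \in R.$$
Adding and subtracting, we find that
\begin{equation}\label{E:ring}
\frac{2\beta^2}{a^2-t}\in R\qquad\text{and}\qquad\frac{4a\beta}{a^2-t}\in R\qquad\text{for all }a\in k.
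\end{equation}
In particular, $k$ is the fraction field of $R$.

Let $\Sigma$ be the set of places $v$ with $R\subseteq\mc O_v$.
It is nonempty, because $R$ is not a field.
For $v\in\Sigma$, the values $v(a^2-t)$ are bounded above by \eqref{E:ring}, so $t$ is not a square in $k_v$.
Since $\scg k$ is finite, weak approximation shows that $\Sigma$ is finite.
Choose a nonzero $\varpi\in R$ with $v(\varpi)>0$ for all $v\in\Sigma$.
No proper valuation ring of $k$ contains $R[1/\varpi]$, so $R[1/\varpi]=k$.

We now show that $\mf a$ is open in the topology defined by $\Sigma$.
Choose $l\geq0$ such that $\varpi^l/4\beta$ and $\varpi^lt/4\beta$ lie in $R$.
Then
$$a^2\in R\quad\Longrightarrow\quad\varpi^la=\frac{\varpi^l(a^2-t)}{4\beta}\cdot\frac{4a\beta}{a^2-t}\in R.$$
Let $r\in\bigcap_{v\in\Sigma}\mf m_v$.
Then $r$ lies in every valuation ring of $k$ containing $R$, so it is integral over $R$.
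Hence there is a least $M\geq0$ with $\varpi^Mr^j\in R$ for all $j\geq 0$.
Taking $a=\varpi^{\lceil M/2\rceil}r^j$ above, we get $M\leq\lceil M/2\rceil+l$, that is, $M\leq2l+1$.
Therefore $\beta\varpi^{2l+1}r\in\mf a$ for all such $r$, and $\mf a$ is open.

The character $\chi$ is trivial on $\mg k$ and on the elements $1+b/\theta$ with $b\in\mf a$.
Hence its kernel is open in the topology induced by $\prod_{v\in\Sigma}\mg K_v$.
Since $\mg K$ is dense in this product, $\chi$ extends to it continuously.
The extension is trivial on the closure $\prod_{v\in\Sigma}\mg k_v$ of $\mg k$.
\end{proof}

As before, $F$ is $k$ or $k(X)$.

\begin{thm}\label{T:step}
Let $\vf$ be an anisotropic deformable form over $F$ which is isotropic over $F(\sqrt t)$ for some $t\in\mg k$.
Then $\vf$ is anisotropic over $k_vF$ for some place $v$ of~$k$.
\end{thm}

\begin{proof}
Let $\Delta$ be the set of $t\in\mg k$ such that $\vf$ is isotropic over $F(\sqrt t)$.
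It is a nonempty finite union of nontrivial square classes.
Let $D=\{x\in\mg k\mid x\Delta=\Delta\}$, a group containing $\sq k$.

For $P\in\mc P(\vf)$, intersect the neighbourhoods of $P^2$ provided by representatives of the square classes in $\Delta$.
For $f$ in this intersection $U_P$ and $a\in k$, we have $f(a)\neq0$ because $\vf$ is anisotropic, and $f(a)\Delta\subseteq\Delta$.
As $\Delta/\sq k$ is finite, we get
\begin{equation}\label{E:values}
f(a)\in D\qquad\text{for all }f\in U_P\text{ and }a\in k.
\end{equation}

We claim that, for some $t\in\Delta$, the group $D$ does not contain all nonzero norms from $k(\sqrt t)$.
Otherwise $-t\in D$ for $t\in\Delta$, so $-1\in\Delta$ and $-D\subseteq\Delta$.
For $x\in D$, the element $1+x$ is then a nonzero norm from $k(\sqrt{-x})$, so it lies in $D$.
Thus $D+D\subseteq D$, which is impossible because $k$ is nonreal.

Fix such a $t$, and let $K=k(\theta)$ with $\theta^2=t$.
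There is a character of $\mg k/D$ whose composite $\chi$ with $\N_{K/k}$ is nontrivial.
Note that $\chi$ is trivial on $\mg k$.
Let $P_0=T^2-t\in\mc P(\vf)$.
By Proposition~\ref{P:large}, there exists $\beta\neq0$ with $P_0(T)P_0(T+\beta)\in U_{P_0}$.
In view of \eqref{E:values}, Proposition~\ref{P:character} applies and gives $\chi=\prod_{v\in\Sigma}\chi_v$.
Choose $v\in\Sigma$ and $z\in\mg K$ with $\chi_v(z)=-1$.

Suppose that $\vf$ is isotropic over $k_vF$.
As the henselisation is existentially closed in $k_v$, the form is isotropic over $LF$ for a finite extension $L/k$ inside $k_v$.
So some $P\in\mc P(\vf)$ has a root $\rho\in k_v$.
By Proposition~\ref{P:large}, there exists $\lambda\in\mg k$ with $\N_{K/k}(P+\lambda z)\in U_P$.
By \eqref{E:values},
$$\chi(P(a)+\lambda z)=1\qquad\text{for all }a\in k.$$
Choose $a$ very close to $\rho$ at $v$ and very large at the other places $w\in\Sigma$.
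Then $\chi_v(P(a)+\lambda z)=\chi_v(z)=-1$, while $\chi_w(P(a)+\lambda z)=\chi_w(P(a))=1$.
This is a contradiction.
\end{proof}

\begin{cor}\label{C:LGP}
Let $\vf$ be a form of dimension at least $3$ over $F=k$, or a form over $F=k(X)$ satisfying the hypotheses of Theorem~\ref{T:def1}.
If $\vf$ is isotropic over $k_vF$ for every place $v$ of $k$, then $\vf$ is isotropic.
\end{cor}
\begin{proof}
All hypotheses pass to finite extensions of $k$.
The form is isotropic over $LF$ for some finite extension $L/k$, by Tsen's theorem when $F=k(X)$.
Write $L/k$ as a tower of quadratic extensions.
At each level the form is deformable, by Proposition~\ref{P:def0} or Theorem~\ref{T:def1}, so isotropy descends by Theorem~\ref{T:step}.
\end{proof}

\section{Complete base fields}\label{S:complete}

In this section $K$ is complete for a valuation $v$ of rank one, with residue field $\kappa$ and value group $\Gamma$.
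The nondyadic case is a known consequence of Mehmeti's local-global principle. We include the deduction, because we only have information on rational function fields over extensions of $\kappa$.

\begin{prop}\label{P:nondyadic}
Assume that $\kappa$ has characteristic different from $2$ and that $e=[\Gamma:2\Gamma]$ is finite.
Let $m\geq 1$ be such that $u(\kappa')\leq m$ and $u(\kappa'(X))\leq2m$ for all finite extensions $\kappa'/\kappa$.
Then $u(K)\leq em$ and $u(K(X))\leq2em$.
\end{prop}
\begin{proof}
By Springer's theorem, all finite extensions of $K$ have $u$-invariant at most $em$.
By \cite{Meh}, a form of dimension at least $3$ over $K(X)$ is isotropic if it is isotropic over the completions at all valuations $w$ of rank one that are trivial on $K$ or extend $v$.
So it is enough to bound the $u$-invariants of these completions by $2em$.

This is clear when $w$ is trivial on $K$.
Otherwise the $u$-invariant is $[\Gamma_w:2\Gamma_w]\,u(\kappa_w)$, where $\Gamma_w$ is the value group.
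If $\kappa_w/\kappa$ is transcendental, then $\Gamma_w/\Gamma$ is finite, so $[\Gamma_w:2\Gamma_w]=e$, and $\kappa_w$ is a rational function field over a finite extension of $\kappa$, by \cite{Ohm}.
If $\kappa_w/\kappa$ is algebraic, then $u(\kappa_w)\leq m$, and $[\Gamma_w:2\Gamma_w]\leq2e$ because $\Gamma_w/\Gamma$ has rational rank at most one.
\end{proof}

In the dyadic case we use Euler characteristics, in the manner of \cite{ELW}.

\begin{lem}\label{L:frob}
Let $Y$ be a proper scheme over a perfect field of characteristic $2$.
If some coherent sheaf on $Y$ has odd Euler characteristic, then $Y$ has a closed point of odd degree.
\end{lem}
\begin{proof}
By d\'evissage we may assume that $Y$ is integral, that $\chi(\mc O_Y)$ is odd, and that sheaves with smaller support have even Euler characteristic.
The direct image of $\mc O_Y$ under Frobenius has rank $2^{\dim Y}$ and the same Euler characteristic as $\mc O_Y$.
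So $\chi(\mc O_Y)\equiv2^{\dim Y}\chi(\mc O_Y)\bmod 2$, and $\dim Y=0$.
\end{proof}

\begin{prop}\label{P:dyadic}
Assume that $\kappa$ has characteristic $2$, and that $K$ is $2$-special with finitely many square classes.
Then $u(K)\leq2$ and $u(K(X))\leq4$.
\end{prop}
\begin{proof}
We first show that $K$ is perfectoid.
The group $\Gamma$ is $3$-divisible, hence dense in $\mathbb R$.
If $1+x$ is a square and $0<v(x)<v(4)$, then $v(x)\in2\Gamma$.
So if $\Gamma\neq2\Gamma$, elements $1+x$ with distinct values $v(x)\notin2\Gamma$ in this range give infinitely many square classes.
Thus $\Gamma=2\Gamma$.
The finite group $\scg\kappa$ is the projective space of $\kappa$ over $\kappa^2$, so $\kappa$ is perfect.
Each square class of $K$ therefore meets $1+\mf m_v$.
By finiteness, there exists $\eta>0$ such that every $a\in\mg K$ satisfies $v(a-b^2)\geq v(a)+\eta$ for some $b\in K$.
By iteration, every element of $\mc O_v$ is a square modulo $2$. Hence $K$ is perfectoid.

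Let $K'$ be an ultrapower of $K$ for a nonprincipal ultrafilter on $\mathbb N$, and let $w$ be the coarsest coarsening of its valuation with $w(2)>0$.
By a theorem of Jahnke and Kartas \cite{JK}, every finite extension of the henselian field $(K',w)$ is unramified.
So $(K',w)$ is a tame field with divisible value group.
Its residue field $\kappa'$ is perfect of characteristic $2$, and like $K'$ it has no proper extension of odd degree.
By Kuhlmann's Ax-Kochen-Ershov principle \cite{Kuh}, a tame field is existentially closed in a valued extension if this holds for the value groups and for the residue fields.
For a nontrivial divisible value group, the first condition is automatic.

By the Tsen-Lang argument, it suffices to show that $r$ quadratic forms in $N>2r$ variables, possibly degenerate, have a nontrivial common zero over $K$.
We may look for it over $K'$.
Let $Z\subseteq\pp^{N-1}_{K'}$ be their zero scheme.
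The homology of their Koszul complex is supported on $Z$, and the complex has Euler characteristic
$$\sum_{i=0}^r(-1)^i\binom ri\chi(\mc O(-2i))=1.$$
So there is an integral closed subscheme $Y\subseteq Z$ with $\chi(\mc O_Y)$ odd.
Take it of minimal dimension.
Then $\chi(\mc O_{Y'})$ is odd for every integral $Y'$ with a projective birational morphism to $Y$.

Consider the integral projective $\mc O_w$-models of $K'(Y)$ that dominate the closure of $Y$ in $\pp^{N-1}_{\mc O_w}$.
They are flat and hence finitely presented over $\mc O_w$, so their special fibres have odd Euler characteristic.
By Lemma~\ref{L:frob}, each special fibre has a $\kappa'$-point.
Take an ultrafilter on the directed set of models which contains all final segments.
It turns these points into a compatible system of points with values in an ultrapower of $\kappa'$.
The union of their local rings is a valuation ring of $K'(Y)$ extending $\mc O_w$, and its residue field embeds over $\kappa'$ into this ultrapower.
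Hence $K'$ is existentially closed in $K'(Y)$, and $Y(K')\neq\emptyset$.
\end{proof}

\section{The $u$-invariant of the rational function field}\label{S:main}

Condition $(ii)$ of Theorem~\ref{T:def1} concerns only multiples of binary forms. For these it holds automatically.

\begin{lem}\label{L:binary}
A form over $k(X)$ of dimension at least $4$ which is divisible by a binary form satisfies Condition $(ii)$ of Theorem~\ref{T:def1}.
\end{lem}
\begin{proof}
Over any extension, such a form is hyperbolic or similar to the trace form of a hermitian form for a quadratic field extension.
In the second case its Witt index is even.
So, if it is isometric to $\hh\perp\psi$, then $\psi$ is isotropic.
\end{proof}

\begin{thm}\label{T:binary}
Let $k$ be admissible, and let $\vf$ be a form over $k(X)$ of dimension at least $6$ which is divisible by a binary form.
If $\vf$ is isotropic over $k(X)_c$ for all closed points $c$ of $\pp^1_k$ and over $k_v(X)$ for all places $v$ of $k$, then $\vf$ is isotropic.
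\end{thm}
\begin{proof}
Combine Lemma~\ref{L:binary} with Corollary~\ref{C:LGP}.
\end{proof}

\begin{thm}\label{T:main}
Let $k$ be a nonreal $2$-special field with finitely many square classes, and set $m=2^{\nu(k)}$.
Then $u(L)\leq m$ and $u(L(X))\leq2m$ for every finite extension $L/k$.
\end{thm}

\begin{proof}
If $m=1$, then $k$ is algebraically closed and the statement is Tsen's theorem.
Let $m\geq2$.

Assume first that $k$ is admissible.
Let $\delta(k)$ be its transcendence degree over the prime field, increased by one in characteristic zero.
Then $\delta(\kappa_v)<\delta(k)$ for every place $v$.
We argue by induction on $\delta(k)$. Note that $k$ has no places when $\delta(k)=0$.

Let $L/k$ be finite, $w$ a place of $L$, and $v$ its restriction to $k$.
We claim that
\begin{equation}\label{E:local}
u(L_w)\leq m\qquad\text{and}\qquad u(L_w(X))\leq2m.
\end{equation}
The field $L_w$ is $2$-special and has finitely many square classes.
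If $w$ is dyadic, then Proposition~\ref{P:dyadic} gives \eqref{E:local}.
Otherwise $\kappa_v$ is admissible.
Write $[\Gamma_v:2\Gamma_v]=[\Gamma_w:2\Gamma_w]=2^j$ for the value groups.
An anisotropic Pfister form over $\kappa_v$ lifts to one over $k$, and the lift stays anisotropic when we add $j$ slots whose values are independent modulo $2\Gamma_v$.
Hence $j+\nu(\kappa_v)\leq\nu(k)$.
The induction hypothesis for $\kappa_v$ and Proposition~\ref{P:nondyadic} now give \eqref{E:local}.

By \eqref{E:local} and Corollary~\ref{C:LGP}, we have $u(L)\leq m$ for all finite $L/k$.
It follows that a form of dimension greater than $2m$ over $L(X)$ is isotropic over all completions at closed points.
By \eqref{E:local}, it is also isotropic over all fields $L_w(X)$.
By Theorem~\ref{T:binary}, it is therefore isotropic if it is divisible by a binary form.

Now let $\vf$ be any form of dimension $2m+1$ over $L(X)$.
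Let $L'/L$ be finite with $\vf_{L'(X)}\simeq\hh\perp\psi$, and let $g\in\mg{L'(X)}$.
The form $\psi\perp-g\psi$ has dimension $4m-2>2m$ and is divisible by a binary form, so it is isotropic.
Thus $\vf$ satisfies the hypotheses of Theorem~\ref{T:def1}, and it is isotropic by Corollary~\ref{C:LGP}.

In general, $k$ is the directed union of its relatively algebraically closed subfields $k_0$ of finite transcendence degree, and these are $2$-special.
If $k_0$ is big enough, then it is nonreal, it has the same square class group as $k$, and the finitely many $(\nu(k)+1)$-fold Pfister forms are isotropic over it.
Such a $k_0$ is admissible, with $\nu(k_0)\leq\nu(k)$.
Any form over $L$ or $L(X)$ has its constants in a finite extension of such a field $k_0$, so the statement follows.
\end{proof}

\begin{cor}\label{C:main}
Let $E$ be a nonreal field whose absolute Galois group has finitely generated Sylow $2$-subgroups.
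Then $c=\cd_2(E)$ is finite, $u(E)\leq2^c$ and $u(E(X))=2^{c+1}$.
Every function field in one variable over $E$ has finite $u$-invariant.
\end{cor}
\begin{proof}
Let $k$ be an odd closure of $E$.
It satisfies the hypotheses of Theorem~\ref{T:main}, and $c=\nu(k)<\infty$.
By Springer's theorem, $u(E)\leq u(k)\leq2^c$ and $u(E(X))\leq u(k(X))\leq2^{c+1}$.
An anisotropic $c$-fold Pfister form over $k$ is defined over a finite separable extension $L/E$.
As $L$ is the residue field of a discrete valuation on $E(X)$, we get $u(E(X))\geq2u(L)\geq2^{c+1}$.
Finally, finiteness of the $u$-invariant of a nonreal field passes to finite extensions, by \cite{Leep84}.
\end{proof}

\begin{exs}
$(1)$ A quasi-finite field $E$ has Sylow $2$-subgroup $\zz_2$, so $u(E(X))=4$.
The same holds whenever the Sylow $2$-subgroup is free pro-$2$ of finite positive rank.

$(2)$ The field $E$ constructed in \cite[Section~4]{CTM} has a free pro-$2$ absolute Galois group and carries two forms $q_1,q_2$ in five variables without a nontrivial common zero.
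By the Amer-Brumer theorem, $q_1+Xq_2$ is anisotropic over $E(X)$.
So finite rank cannot be omitted in $(1)$, and this field must have infinitely many square classes.
\end{exs}

We end with the statement which needs no condition on square classes.

\begin{thm}\label{T:quartic}
Assume that, for every finite extension $L/E$ and every separable $f\in L[T]$ of degree $2$ or $4$, the affine curve $Y^2=f(T)$ has a point of odd degree over $L$.
Then $u(E(X))\leq4$.
\end{thm}
\begin{proof}
Let $k$ be any finite extension of an odd closure of $E$.
Over $k$, all curves of the given shape have rational points.
The curves $Y^2=aT^2+b$ show that $u(k)\leq2$ for all such $k$.
Hence forms of dimension at least $5$ over $k(X)$ satisfy Condition $(i)$ of Theorem~\ref{T:def1}.

Let $\vf$ be a deformable form over $k(X)$ which is isotropic over $k(\sqrt t)(X)$, where $t\in\mg k\smallsetminus\sq k$.
Set $P=T^2-t$.
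By Proposition~\ref{P:large}, the neighbourhood of $P^2$ given by deformability contains $f=P(T)P(T+\beta)$ for some $\beta\neq0$.
This polynomial is separable, so $tf(a)$ is a square for some $a\in k$, and $\vf$ is isotropic.

Descending a tower of quadratic extensions as in Corollary~\ref{C:LGP}, we see that every form satisfying the hypotheses of Theorem~\ref{T:def1} is isotropic.
By Lemma~\ref{L:binary}, this applies to all $6$-dimensional multiples of binary forms, over each of the fields $k(X)$.
It then applies to all $5$-dimensional forms.
So $u(k(X))\leq4$, and Springer's theorem concludes the proof.
\end{proof}

\end{document}
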